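\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}\newcommand{\ind}[1]{\mathbf 1_{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\quad}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\begin{document}
\title[Sharp thresholds in Wright's Problems 14 and 15]{Sharp Fourier decay thresholds in Wright's Problems 14 and 15}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rates of Fourier decay force weak endpoint bounds for the lacunary maximal operator of a compactly supported measure on $\R^d$. For a regular majorant $\phi$, weak type $(1,1)$ holds for all measures with $|\widehat\mu|\lesssim\phi$ if and only if $\phi\in L^2(\R^d)$. The $H^1\to L^{1,\infty}$ bound holds for all of them if and only if $\phi(\xi)=O(|\xi|^{-d/2})$. We also find the optimal Orlicz class for every such $\phi$: it is $L\log L$ for decay of order less than $d/2$, and $L\log\log L$ at order $d/2$. For each $\phi$, a single singular measure shows that all these statements are sharp. Earlier counterexamples reached only the orders below $d/2$. In a companion result we show that the maximal operator along the parabola is not of weak type $(1,1)$.
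\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivations}
Let $\mu$ be a compactly supported probability measure on $\R^d$, and let $\mu_k$ be its image under $y\mapsto2^ky$. For finite nonempty $S\subseteq\Z$, put
\[
 \M_\mu f:=\sup_{k\in\Z}|f*\mu_k|,\qquad \M_{\mu,S}f:=\max_{k\in S}|f*\mu_k|.
\]
Suppose that, for some $a>0$,
\begin{equation}\label{eq:decay}
 |\widehat\mu(\xi)|\le C(1+|\xi|)^{-a}.
\end{equation}
Then $\M_\mu$ is bounded on $L^p$ for $1<p\le\infty$, by Duoandikoetxea and Rubio de Francia \cite{DR}. Locally it maps $L\log L$ to weak $L^1$, by Christ and Stein \cite{CS}. Following \cite{SW}, Wright posed two endpoint questions in \cite[Section~10]{GOPSS}.

\begin{problem}[Wright's Problem 14]\label{p14}
Does \eqref{eq:decay} imply that $\M_\mu$ maps $L^1$ to $L^{1,\infty}$?
\end{problem}
\begin{problem}[Wright's Problem 15]\label{p15}
Does \eqref{eq:decay} imply that $\M_\mu$ maps $H^1$ to $L^{1,\infty}$?
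\end{problem}

The known positive results for singular measures use the geometry of the support. Christ \cite{Christ} proved the Hardy bound for the sphere. Seeger and Wright \cite{SW} extended it to measures whose smoothing is optimal for the dimension of their support. For the sphere, Seeger, Tao and Wright \cite{STW1} proved a weak $L\log\log L$ bound, which Cladek and Krause \cite{CK} improved.

In general both problems have negative answers. This was shown by Zhou \cite{Zhou} with $a=1/8$, and by Cen, Hong and Wu \cite{CHW} with one singular measure that has every order $a<1/2$. For that measure, both weak norms of $\M_{\mu,S}$ take the largest possible value $\#S$. Fu, Wang and Zhu \cite{FWZ} obtained the same exact norms for spectral Salem measures of any dimension $s\in(0,d]$, and so reached every order $a<d/2$. Zhou \cite{Zhou} asks for the optimal range of orders for which the Hardy bound can fail.

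These works leave open the critical order $d/2$, at which singular measures still exist. They also do not decide how far from $L^1$ the true endpoint lies. We settle both questions.

\subsection{Main results}
A \emph{gauge} is a nonincreasing function $\phi:[0,\infty)\to(0,1]$, equal to $1$ on $[0,1]$, such that for some $A,L\ge1$ and $0<\varepsilon\le1/2$,
\begin{equation}\label{eq:gauge}
 A^{-1}s^{-L}\le\frac{\phi(sr)}{\phi(r)}\le As^{-\varepsilon}\qquad(r,s\ge1).
\end{equation}
Write $\norm\nu_\phi:=\sup_\xi|\widehat\nu(\xi)|/\phi(|\xi|)$. Let $\mathcal P_\phi$ be the class of compactly supported probability measures with $\norm\mu_\phi<\infty$, and define
\[
 \Lambda(t):=\int_{|\xi|^d\le t}\phi(|\xi|)^2\dd\xi,\qquad
 \Phi(t):=t\log\bigl(e+\Lambda(t)\bigr).
\]
As in \cite{CHW}, $\mathfrak C_S(\mu)$ is the best constant in
\[
 \lambda\,|\{\M_{\mu,S}f>\lambda\}|\le C\norm f_1,
\]
and $\mathfrak H_S(\mu)$ is the best constant when $\norm f_1$ is replaced by the atomic norm $\norm f_{H^1}$. Both are at most $\#S$, by Chebyshev's inequality.

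\begin{theorem}[Sharp form of Wright's Problems 14 and 15]\label{thm:main}
Let $d\ge1$ and let $\phi$ be a gauge.
\begin{enumerate}
\item[(a)] Every $\mu\in\mathcal P_\phi$ satisfies
\begin{equation}\label{eq:orlicz}
 |\{\M_\mu f>\lambda\}|\le C_{\mu,\phi}\int_{\R^d}\Phi(|f|/\lambda)\dd x\qquad(\lambda>0).
\end{equation}
\item[(b)] If $\sup_r r^{d/2}\phi(r)<\infty$, then $\M_\mu$ maps $H^1$ to $L^{1,\infty}$ for every $\mu\in\mathcal P_\phi$.
\item[(c)] If $\Lambda(\infty)=\infty$, there is $\mu\in\mathcal P_\phi$, supported on a compact Lebesgue-null subset of $[1,5/4]^d$, such that $\mathfrak C_S(\mu)=\#S$ for all finite nonempty $S\subseteq\Z$. Moreover, there are $c>0$, numbers $t_n\to\infty$ and sets $E_n$ of finite positive measure with
\begin{equation}\label{eq:sharp}
 |\{\M_\mu(t_n\ind{E_n})>1\}|\ge c\,\Phi(t_n)|E_n|.
\end{equation}
Thus, for this $\mu$, \eqref{eq:orlicz} fails with any $\Psi$ in place of $\Phi$ if $\Psi(0)=0$ and $\Psi=o(\Phi)$ at infinity.
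\item[(d)] If $\sup_r r^{d/2}\phi(r)=\infty$, the measure in \textup{(c)} can be chosen so that also $\mathfrak H_S(\mu)=\#S$ for all finite nonempty $S\subseteq\Z$.
\end{enumerate}
Consequently, Problem~\ref{p14} has a positive answer throughout $\mathcal P_\phi$ if and only if $\phi(|\cdot|)\in L^2(\R^d)$. Problem~\ref{p15} has one if and only if $\phi(r)=O(r^{-d/2})$.
\end{theorem}

Table~\ref{tab} gives the result for power decay. Its last row also follows from classical Calder\'on--Zygmund theory. In the middle row the two problems have different answers.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}\toprule
Order in \eqref{eq:decay} & $L^1\to L^{1,\infty}$ & $H^1\to L^{1,\infty}$ & Optimal class\\\midrule
$0<a<d/2$ & can fail & can fail & $L\log L$\\
$a=d/2$ & can fail & always holds & $L\log\log L$\\
$a>d/2$ & always holds & always holds & $L^1$\\\bottomrule
\end{tabular}
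\caption{Theorem~\ref{thm:main} for $\phi(r)=\min\{1,r^{-a}\}$.}\label{tab}
\end{table}

\begin{remark}[Comparison with earlier counterexamples]
Take $\phi(r)=r^{-d/2}(1+\frac14\log r)$ for $r\ge1$. Then (c) and (d) give one measure with decay of every order below $d/2$ and $\mathfrak C_S=\mathfrak H_S=\#S$. This contains the main theorem of \cite{CHW}. Weak type $(1,1)$ can fail even with decay $|\xi|^{-d/2}(\log|\xi|)^{-b}$, precisely when $b\le1/2$. Remarks~\ref{rem:salem} and~\ref{rem:div} add Salem supports and almost everywhere divergence.
\end{remark}

\begin{remark}[The construction and its sources]
The measures in \cite{Zhou,CHW,FWZ} resemble separated point masses over long ranges of scales. This defeats Hardy atoms as well, so by (b) it cannot happen at order $d/2$. Our measure resembles point masses only along the cosets of a lattice, and we test it on a small lattice of cubes. The position of the mass on each coset is dictated by a function of Rudin--Shapiro type \cite{Rudin,Q,CGS}, whose oscillation is shared among many frequency scales. Such sharing is the idea behind the Iva\v sev-Musatov theorem on singular measures with prescribed decay; see \cite{Korner}. The test in (d) is a variant of the one in \cite{CHW}. The proof of (a) divides the scales between $L^1$ and $L^2$ estimates as in \cite{STW1}. The proof of (b) adapts \cite{Christ,SW} to codimension zero, a case excluded from \cite[Theorem~1.1]{SW}.
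\end{remark}

For nonisotropic dilations, no fractal measure is needed. The operator
\[
 \M_{\rm par}f(x):=\sup_{r>0}\frac1r\int_0^r|f(x_1-t,x_2-t^2)|\dd t
\]
is pointwise comparable, for $f\ge0$, to the lacunary maximal operator of the arc $\{(t,t^2):1\le t\le2\}$ under the dilations $(2^kx_1,4^kx_2)$. It is bounded on $L^p$ for $p>1$ (see \cite{StW}). It maps the parabolic Hardy space to weak $L^1$ \cite{Christ}, and it is of weak type $L\log\log L$ \cite{STW2}. To our knowledge, its weak type $(1,1)$ has remained open.

\begin{theorem}[The parabolic form of Problem 14]\label{thm:par}
The operator $\M_{\rm par}$ is not of weak type $(1,1)$ on $\R^2$.
\end{theorem}

\begin{remark}[What is not proved]
Neither theorem decides whether the lacunary spherical maximal operator is of weak type $(1,1)$. The proof of Theorem~\ref{thm:par} relies on the fact that different parabolic dilates of the arc have different tangent directions, which fails for isotropic dilates. We also do not claim spectrality, as in \cite{FWZ}, for our measures.
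\end{remark}

\subsection{Organization}
Section~\ref{sec:main} proves Theorem~\ref{thm:main}, beginning with the construction. It uses two Fourier lemmas, which are proved in Section~\ref{sec:fourier}. Section~\ref{sec:par} proves Theorem~\ref{thm:par} and is independent of the rest.

\subsection{Notation}
We write $\widehat\nu(\xi)=\int e^{-2\pi ix\cdot\xi}\dd\nu(x)$ and identify densities with measures. Implicit constants may depend on $d$ and $\phi$, and in the upper bounds on $\mu$. The side length of a cube $Q$ is $\ell(Q)$, and $sQ$ is its concentric dilate. An atom is a function of mean zero, supported in a cube $Q$ and bounded by $|Q|^{-1}$. The norm $\norm f_{H^1}$ is the infimum of $\sum|c_j|$ over all representations $f=\sum c_ja_j$ by atoms, so $\norm f_1\le\norm f_{H^1}$.

Put $e_j:=2^{jd}\phi(2^j)^2$ for $j\ge0$. Since $\phi$ is nonincreasing,
\begin{equation}\label{eq:Lambda}
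 \Lambda(st)\le s\Lambda(t),\qquad
 \Lambda(t)\asymp\sum_{1\le2^{jd}\le t}e_j,\qquad
 t\,\phi(t^{1/d})^2\lesssim\Lambda(t)\qquad(s,t\ge1).
\end{equation}
By \eqref{eq:gauge}, $\phi(|\xi-\xi'|)\le A(1+|\xi'|)^L\phi(|\xi|)$. Convolving on the Fourier side therefore gives
\begin{equation}\label{eq:mult}
 \norm\theta_\phi<\infty,\qquad \norm{\theta V}_\phi\le C_\theta\norm V_\phi
 \qquad(\theta\in C_c^\infty,\ V\in L^1).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
\subsection{Two Fourier lemmas and the common setup}\label{sub:setup}
Let $h$ be a prime, $q:=h^d$ and $G:=(\Z/h\Z)^d$. When representatives are needed, we identify $G$ with $\{0,\dots,h-1\}^d$.

\begin{lemma}[Flat digits]\label{lem:RS}
For each $n\ge1$ there is a map $g_n:\{0,\dots,h^n-1\}^d\to G$ that is bijective on every block $hc+\{0,\dots,h-1\}^d$ of its domain and satisfies
\[
 \Bigl|\sum_c\chi(g_n(c))e^{-2\pi ic\cdot\xi}\Bigr|\le q^{1+n/2}
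\]
for all $\xi\in\R^d$ and all nontrivial characters $\chi$ of $G$.
\end{lemma}

\begin{lemma}[Oscillation shared among many scales]\label{lem:flat}
Suppose that $\Lambda(\infty)=\infty$, $0<\eta<1/8$, $q>16$ and $0<\gamma\le q^{-2}$. Then there exist an integer $N\ge1$ with $\Lambda(2^{Nd})\lesssim\gamma^{-1}$, a partition of $[0,1)^d$ into cubes of side at least $2^{-N}$, called cells, and functions $g:[0,1)^d\to G$ and $\beta\in C_c^\infty((0,1)^d)$ with the following properties.
\begin{enumerate}
\item[(i)] The map $g$ is constant on each cell and takes each value on a set of measure $1/q$.
\item[(ii)] We have $0\le\beta\le1$. For each cell $P$, $\beta=0$ near $\partial P$ and $\beta=1$ on $(1-2\eta)P$.
\item[(iii)] For every nontrivial character $\chi$, the function $V_\chi:=\beta\cdot(\chi\circ g)$ satisfies $\norm{V_\chi}_\phi\le C_\eta q^{3/2}\gamma^{1/2}$.
\end{enumerate}
\end{lemma}

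Let $\mathcal W$ be the set of smooth probability densities with compact support in $\Omega:=(1,5/4)^d$. Let $w\in\mathcal W$, $0<\eta<1/8$, and let $K\ge2$ be an integer. We call $(w',f,\lambda)$ an \emph{$(\eta,K)$-refinement} of $w$ if
\[
 w'\in\mathcal W,\qquad\supp w'\subseteq\supp w,\qquad\norm{w'-w}_\phi\le\eta,
\]
if $f\ne0$ is bounded and supported in $[0,1/4]^d$, and if $\lambda>0$ satisfies
\begin{equation}\label{eq:refine}
 \lambda\,|\{|f*w'_k|\ge\lambda\}|\ge(1-C_d\eta)\norm f_1\qquad(0\le k\le K).
\end{equation}
Here $C_d$ is a sufficiently large constant that depends only on $d$.

In the two constructions below, $w'$ need not have integral one, but $\norm{w'-w}_\phi$ can be made arbitrarily small. Since $|\int w'-1|\le\norm{w'-w}_\phi$, we may divide $w'$ and $\lambda$ by $\int w'$ at the end. We do so without further comment.

Both constructions begin by cutting $w$ into layers of equal height. Fix $0<\kappa<\eta/2$, and let $p$ be an integer with $p\kappa\ge\max w$. Note that
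\[
 w-\kappa\le\kappa\,\#\{\ell\ge1:\ell\kappa<w\}\le w.
\]
For $1\le\ell\le p$, choose $\theta_\ell\in C_c^\infty(\{w>\ell\kappa\})$ with $0\le\theta_\ell\le\kappa$, equal to $\kappa$ on an open set $U_\ell$ that nearly exhausts $\{w>\ell\kappa\}$. With $\theta_0:=w-\sum_{\ell\ge1}\theta_\ell$, we can arrange that
\begin{equation}\label{eq:layers}
 w=\sum_{\ell=0}^p\theta_\ell,\qquad\theta_\ell\ge0,\qquad\kappa\sum_{\ell=1}^p|U_\ell|>1-\eta.
\end{equation}
These choices depend only on $w$ and $\eta$. For large $K$, choose a prime $h$ and shifts $z_\ell$ with
\[
 16^K<h<2\cdot16^K,\qquad z_\ell:=(2\ell\,8^K,0,\dots,0)\in G\quad(0\le\ell\le p).
\]
We take $K$ so large that $2(p+1)8^K<h$.

\subsection{The $L^1$ refinement}
\begin{lemma}\label{lem:L1}
Suppose that $\Lambda(\infty)=\infty$. For $w\in\mathcal W$, $0<\eta<1/8$ and all sufficiently large $K$, there is an $(\eta,K)$-refinement $(w',\ind E,\lambda)$ of $w$ with
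\[
 |\supp w'|\le3d\eta,\qquad\lambda\le1/K,\qquad\log\bigl(e+\Lambda(1/\lambda)\bigr)\le CK.
\]
The constant $C$ depends only on $d$ and $\phi$.
\end{lemma}
\begin{proof}
\step{Step 1. The new density.}
Apply Lemma~\ref{lem:flat} with $\gamma:=q^{-6}h^{-2L}$. Let $F$ be the function on $G$ that equals $q2^{-Kd}$ on $\{0,\dots,2^K-1\}^d$ and vanishes elsewhere. It has mean one. Write each $x\in\R^d$ as $x=(\nu+u)/h$, with $\nu\in\Z^d$ and $u\in[0,1)^d$, and define
\[
 w'(x):=(1-\beta(u))\,w(x)+\beta(u)\sum_{\ell=0}^p\theta_\ell(x)F\bigl(\nu+g(u)-z_\ell\bigr).
\]
This function is smooth, nonnegative and supported in $\supp w$.

If $w'(x)\ne0$, then $x\in[1,2)^d$. Moreover, either $u$ lies outside all the cubes $(1-2\eta)P$, or $\nu+g(u)$ takes one of at most $(p+1)2^{Kd}$ values. These conditions describe a finite union of boxes, so for large $K$,
\[
 |\supp w'|\le2d\eta+(p+1)2^{Kd}/q\le3d\eta.
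\]

\step{Step 2. The Fourier estimate.}
Expand $F=1+\sum_{\chi\ne1}c_\chi\chi$, where $|c_\chi|\le1$. Then
\[
 w'(x)-w(x)=\sum_{\ell=0}^p\theta_\ell(x)\sum_{\chi\ne1}c_\chi\overline{\chi(z_\ell)}
 \sum_{\nu\in\{h,\dots,2h-1\}^d}\chi(\nu)V_\chi(hx-\nu).
\]
The Fourier transform of the innermost sum has modulus at most
\[
 |\widehat{V_\chi}(\xi/h)|\le Ah^L\norm{V_\chi}_\phi\,\phi(|\xi|).
\]
By \eqref{eq:mult} and Lemma~\ref{lem:flat}(iii),
\[
 \norm{w'-w}_\phi\le C_{w,\eta}\,q^{5/2}h^L\gamma^{1/2}=C_{w,\eta}\,q^{-1/2},
\]
which tends to zero as $K\to\infty$.

\step{Step 3. A lattice of small cubes.}
Put
\[
 \delta:=\frac{\eta2^{-N}}h,\qquad
 E:=\bigcup_{\alpha\in\{0,\dots,4^K-1\}^d}\Bigl(\frac{2^K\alpha}h+[0,\delta]^d\Bigr),\qquad
 \lambda:=\kappa q2^{-Kd}\delta^d.
\]
Then $E\subseteq[0,2^{-K}]^d$ and $|E|=4^{Kd}\delta^d$. For $0\le k\le K$,
\begin{equation}\label{eq:conv}
 \ind E*w'_k(2^kx)=\sum_\alpha\int_{[0,2^{-k}\delta]^d}w'\Bigl(x-\frac{2^{K-k}\alpha}h-y\Bigr)\dd y.
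\end{equation}
Let $T_k:=\{2^K,\dots,2^{-k}8^K-1\}^d$. For $1\le\ell\le p$, let $X_{k,\ell}$ consist of the points $x=(\nu+u)/h$ such that
\begin{enumerate}
\item the $2^{-K}$-neighborhood, in the maximum norm, of $(\nu+[0,1)^d)/h$ lies in $U_\ell$;
\item $u\in(1-4\eta)P$ for some cell $P$;
\item $\nu+g(u)-z_\ell$ is congruent modulo $h$ to some $n\in T_k$.
\end{enumerate}
Take $x\in X_{k,\ell}$. In \eqref{eq:conv} we have $hy\in[0,\eta2^{-N}]^d$, so $u-hy\in(1-2\eta)P$. Together with (1), this shows that the integrand is at least $\kappa F(n-2^{K-k}\alpha)$.

Each interval $(n_i-2^K,n_i]$ contains exactly $2^k$ multiples of $2^{K-k}$, and they lie in $(0,2^{-k}8^K)$. Hence $F(n-2^{K-k}\alpha)=q2^{-Kd}$ for at least $2^{kd}$ of the indices $\alpha$. It follows that
\begin{equation}\label{eq:height}
 \ind E*w'_k(2^kx)\ge2^{kd}\cdot(2^{-k}\delta)^d\cdot\kappa q2^{-Kd}=\lambda\qquad(x\in X_{k,\ell}).
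\end{equation}
The point is that this height does not depend on $k$.

\step{Step 4. The size of the level set.}
For fixed $k$ the sets $X_{k,\ell}$ are disjoint, because the sets $T_k+z_\ell$ are disjoint in $G$. By Lemma~\ref{lem:flat}(i), conditions (2) and (3) select the exact proportion $(1-4\eta)^d\#T_k/q$ of each cube $(\nu+[0,1)^d)/h$. As $K\to\infty$, the cubes satisfying (1) exhaust $U_\ell$. Also
\[
 \#T_k\ge(1-2^{-K})^d(2^{-k}8^K)^d.
\]
Thus \eqref{eq:layers} and \eqref{eq:height} give, for large $K$,
\[
 \lambda\,|\{\ind E*w'_k\ge\lambda\}|\ge\lambda\,2^{kd}\,\frac{1-C_d\eta}{\kappa q}\,(2^{-k}8^K)^d=(1-C_d\eta)|E|.
\]
This is \eqref{eq:refine}.

Finally, $\lambda=\kappa\eta^d2^{-(K+N)d}\le2^{-K}$. By \eqref{eq:Lambda},
\[
 \Lambda(1/\lambda)\le\kappa^{-1}\eta^{-d}2^{Kd}\Lambda(2^{Nd})\le C_{w,\eta}2^{Kd}q^6h^{2L}.
\]
Take logarithms. For large $K$ the constant $C_{w,\eta}$ is absorbed, and the last assertion follows.
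\end{proof}

\subsection{The Hardy refinement}
Fix a nonnegative $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{m\in\Z^d}\psi(x-m)=1$. In particular $\int\psi=1$.

\begin{lemma}\label{lem:H1}
Suppose that $\sup_rr^{d/2}\phi(r)=\infty$. For $w\in\mathcal W$, $0<\eta<1/8$ and all sufficiently large $K$, there is an $(\eta,K)$-refinement $(w',f,\lambda)$ of $w$ in which $f$ is an atom with $\norm f_1=1$.
\end{lemma}
\begin{proof}
\step{Step 1. The new density.}
Fix a large $K$, and hence $h$. Let $R:=h^{n+1}$ and $\mathbf 1:=(1,\dots,1)$. For $c\in\{0,\dots,h^n-1\}^d$, let $s_{c,\ell}\in\{0,\dots,h-1\}^d$ represent $g_n(c)+z_\ell$. Define
\[
 x_{c,\ell}:=\mathbf1+\frac{hc+s_{c,\ell}}R,\qquad
 W_\ell(x):=q\sum_c\psi\bigl(R(x-x_{c,\ell})\bigr),\qquad
 w':=\sum_{\ell=0}^p\theta_\ell W_\ell.
\]
Orthogonality of characters gives
\[
 W_\ell(x)=\sum_\chi\sum_{s\in G}\chi(z_\ell-s)\sum_c\chi(g_n(c))\,\psi\bigl(R(x-\mathbf1)-hc-s\bigr).
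\]
The trivial character contributes a function equal to $1$ on $\Omega$. By Lemma~\ref{lem:RS}, the Fourier transform of the remaining terms has modulus at most
\[
 q^{3+n/2}R^{-d}|\widehat\psi(\xi/R)|\lesssim q^{5/2}R^{-d/2}\,\frac{\phi(|\xi|)}{\phi(R)}.
\]
So $\norm{w'-w}_\phi\le C_{w,\eta}q^{5/2}/(R^{d/2}\phi(R))$, by \eqref{eq:mult}. As $\phi$ is nonincreasing, $R^{d/2}\phi(R)$ is unbounded along the powers of $h$. Hence this error is arbitrarily small for suitable, arbitrarily large $n$.

\step{Step 2. Isolated bumps.}
Call a pair $(c,\ell)$ with $\ell\ge1$ good if the cube $\mathbf1+h(c+[0,1]^d)/R$ lies in $U_\ell$ and all coordinates of $s_{c,\ell}$ lie in $[2\cdot8^K,h-2\cdot8^K]$. Since $g_n$ is bijective on blocks, the second condition holds for a proportion $1-O(2^{-K})$ of each block. The blocks correspond to cubes of side $h^2/R$, which tends to zero. By \eqref{eq:layers}, for large $n$ there are at least $(1-O(\eta))R^d/(\kappa q)$ good pairs.

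The bump of $w'$ belonging to a good pair has mass $\kappa qR^{-d}$. Its center $x_{c,\ell}$ is at distance at least $2\cdot8^K/R$, in the maximum norm, from every other center.

\step{Step 3. The atom.}
Let $\delta:=8^K/R$. Let $f$ equal $\delta^{-d}$ on one half of $[0,\delta]^d$ and $-\delta^{-d}$ on the other half, the cube being cut at $x_1=\delta/2$. Put $\lambda:=\delta^{-d}\kappa qR^{-d}$.

Let $0\le k\le K$, let $(c,\ell)$ be good, and let $x\in x_{c,\ell}+[0,2^{-k}\delta]^d$. Only the bump $(c,\ell)$ contributes to
\[
 f*w'_k(2^kx)=\int f\bigl(2^k(x-y)\bigr)w'(y)\dd y.
\]
If $x$ is farther than $1/R$ from the boundaries of both halves of this cube, then $f(2^k(x-y))$ is constant on the bump, and the integral has modulus $\lambda$. Since $2^{-k}\delta\ge4^K/R$, this holds on a proportion $1-O(4^{-K})$ of the cube. The cubes of distinct good pairs are disjoint. Therefore
\[
 \lambda\,|\{|f*w'_k|\ge\lambda\}|\ge(1-C_d\eta)\,\lambda\,2^{kd}(2^{-k}\delta)^d\frac{R^d}{\kappa q}=1-C_d\eta.\qedhere
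\]
\end{proof}

\subsection{The fixed measure}
\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(c)} and \textup{(d)}]
The hypothesis of (d) implies that of (c), by \eqref{eq:Lambda}. Start with any $w_0\in\mathcal W$ and $\eta_1<1/8$. At stage $n$, choose an $(\eta_n,K_n)$-refinement $(w_n,f_n,\lambda_n)$ of $w_{n-1}$ with $K_n\ge n$. For (c), use Lemma~\ref{lem:L1} at every stage. For (d), alternate Lemmas~\ref{lem:L1} and~\ref{lem:H1}. After stage $n$, choose $\eta_{n+1}\le\eta_n/2$ so small that
\begin{equation}\label{eq:eta}
 (2\eta_{n+1})^2\norm{f_n}_2^2\le\eta_n^3\lambda_n\norm{f_n}_1.
\end{equation}

The supports of the $w_n$ are nested and their Fourier transforms converge uniformly. So $w_n$ converges weakly to a probability measure $\mu$, with $\norm{\mu-w_n}_\phi\le2\eta_{n+1}$. Thus $\mu\in\mathcal P_\phi$. Its support lies in $\bigcap_n\supp w_n$, which is null by Lemma~\ref{lem:L1}.

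Since $\phi\le1$, Plancherel's theorem gives $\norm{f_n*(\mu-w_n)_k}_2\le2\eta_{n+1}\norm{f_n}_2$. By Chebyshev's inequality and \eqref{eq:eta}, $|f_n*(\mu-w_n)_k|<\eta_n\lambda_n$ outside a set of measure at most $\eta_n\norm{f_n}_1/\lambda_n$. Together with \eqref{eq:refine}, this yields
\[
 \lambda_n\,|\{|f_n*\mu_k|>(1-\eta_n)\lambda_n\}|\ge\bigl(1-(C_d+1)\eta_n\bigr)\norm{f_n}_1\qquad(0\le k\le K_n).
\]
For $k\ge0$, the function $f_n*\mu_k$ is supported in $[2^k,2^{k+1})^d$, so these level sets are disjoint. Hence, uniformly over $S\subseteq\{0,\dots,K_n\}$,
\begin{equation}\label{eq:final}
 \lambda_n\,|\{\M_{\mu,S}f_n>(1-\eta_n)\lambda_n\}|\ge(1-o(1))\,\#S\,\norm{f_n}_1.
\end{equation}
Letting $n\to\infty$ gives $\mathfrak C_S(\mu)=\#S$ for finite nonempty sets $S$ of nonnegative integers. Along the stages given by Lemma~\ref{lem:H1}, where $\norm{f_n}_{H^1}=1$, it gives $\mathfrak H_S(\mu)=\#S$. A dyadic dilation of $f$ shows that both constants are unchanged when $S$ is translated. This covers every $S$.

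At the stages given by Lemma~\ref{lem:L1} we have $f_n=\ind{E_n}$. Put $t_n:=((1-\eta_n)\lambda_n)^{-1}$. Then $t_n\to\infty$ and $\Phi(t_n)\lesssim K_nt_n$. So \eqref{eq:final} with $S=\{0,\dots,K_n\}$ gives \eqref{eq:sharp} for large $n$.
\end{proof}

\begin{remark}[Salem supports]\label{rem:salem}
For $\phi(r)=\min\{1,r^{-a}\}$ with $0<a\le d/2$, the support of $\mu$ can be given Hausdorff and Fourier dimension $2a$. The decay gives the lower bound for both dimensions, so only $a<d/2$ needs an argument.

Let $m:=\lceil R^{2a}\log^2R\rceil$, let $X_1,\dots,X_m$ be independent and uniform in $[1/2,3/2]^d$, and put $V:=m^{-1}\sum_iR^d\psi(R(\cdot-X_i))$. For large $R$, $\E V=1$ on $\Omega$. The Fourier transform of $V-\E V$ is $\widehat\psi(\xi/R)D(\xi)$, where $|D|\le2$ and $|\nabla D|\lesssim1$. Hoeffding's inequality on an $R^{-d}$-grid gives a realization with $|D(\xi)|\lesssim\sqrt{\log R/m}$ for $|\xi|\le R^2$. By \eqref{eq:mult} and the rapid decay of $\widehat\psi$, we get $\norm{wV-w}_\phi\le C_w(\log R)^{-1/2}$. The support of $wV$ is covered by $m$ cubes of side $2/R$. Inserting the normalized step $w\mapsto wV$ between consecutive stages, with $R$ large, gives $\dim_H\supp\mu\le2a$.
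\end{remark}

\begin{remark}[Divergence]\label{rem:div}
Let $\mu$ be as in (c), and let $\Psi\ge0$ be nondecreasing with $\Psi(0)=0$ and $\Psi=o(\Phi)$. Then there is a nonnegative $f\in L^1$ with $\int\Psi(f)<\infty$ and $\limsup_{k\to-\infty}f*\mu_k=\infty$ almost everywhere in $[0,1]^d$.

This follows from the standard argument with random translations. Let $F_n$ be the level set in \eqref{eq:final} for $S=\{0,\dots,K_n\}$. By \eqref{eq:Lambda}, for each $j\ge1$ we can choose $n=n(j)$ with $(\Psi(jt_n)+jt_n)|E_n|\le2^{-j}|F_n|$. After a dyadic dilation, $E_n$ and $F_n$ lie in $[0,1]^d$ and all scales involved are below $-j$. Translate both sets by $\lceil1/|F_n|\rceil$ independent vectors, uniform in $[-1,1]^d$. Each point of $[0,1]^d$ lies in a translate of $F_n$ with probability bounded below. By the Borel--Cantelli lemma, almost surely this happens at almost every point for infinitely many $j$. Let $f$ be the supremum of all the translates of the functions $jt_n\ind{E_n}$.
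\end{remark}

\subsection{The Orlicz upper bound}
Fix a Schwartz function $\zeta$ with $|\widehat\zeta|\ge1$ on the unit ball, and put $\zeta_R:=R^d\zeta(R\,\cdot)$. Then
\begin{equation}\label{eq:ball}
 \int_{|\xi|\le R}|\widehat B|^2\le\norm{B*\zeta_R}_2^2.
\end{equation}
We also use that $\M_\mu$ is bounded on $L^2$ \cite{DR}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
\step{Step 1. Decomposition.}
We may take $\lambda=1$ and, since $\Phi(t)\ge t$, assume $f\in L^1$. The Calder\'on--Zygmund decomposition at height one gives disjoint dyadic cubes $Q$ with $\sum|Q|\le\norm f_1$ and $\int_Q|f|\le2^d|Q|$. It writes $f=f_0+\sum b_Q$, where $\norm{f_0}_2^2\lesssim\norm f_1$ and $b_Q$ is $f$ minus its mean, restricted to $Q$.

The term $f_0$ is controlled by the $L^2$ bound. If $2^k\le\ell(Q)$, then $b_Q*\mu_k$ is supported in $C_\mu Q$, and we discard the union of these cubes. It remains to estimate
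\[
 \sup_k\Bigl|\sum_{s\ge1}\ \sum_{\ell(Q)=2^{k-s}}b_Q*\mu_k\Bigr|.
\]
Define
\[
 T_s:=\sup\{t\ge1:\Lambda(t)\le2^{\varepsilon s}\Lambda(1)\}\in[1,\infty].
\]
Split $b_Q=b'_{Q,s}+b''_{Q,s}$, where the two terms are formed in the same way as $b_Q$ from $f\ind{\{|f|>T_s\}}$ and $f\ind{\{|f|\le T_s\}}$.

\step{Step 2. Large values.}
If $T_s<t$, then $s\lesssim\log(e+\Lambda(t))$. So the contribution of the terms $b'_{Q,s}$ has $L^1$ norm at most
\[
 \sum_{s\ge1}\sum_Q\norm{b'_{Q,s}}_1\le2\int|f|\,\#\{s:T_s<|f|\}\lesssim\int\Phi(|f|).
\]

\step{Step 3. Small values.}
Let $B_{k,s}:=\sum_{\ell(Q)=2^{k-s}}b''_{Q,s}$. We claim that
\begin{equation}\label{eq:L2}
 \norm{B_{k,s}*\mu_k}_2^2\lesssim2^{-\varepsilon s}\sum_{\ell(Q)=2^{k-s}}|Q|.
\end{equation}
By scaling we may assume $k=s$, so that $B:=B_{s,s}$ is supported on $n$ unit cubes, say. On each of them $B$ has mean zero and $L^1$ norm $O(1)$, and $\norm B_2^2\lesssim nT_s$.

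For $R\ge1$, we have $\norm{B*\zeta_R}_1\lesssim n$ and $\norm{B*\zeta_R}_\infty\lesssim R^d$. For $R\le1$, cancellation gives $\norm{B*\zeta_R}_1\lesssim nR$ and $\norm{B*\zeta_R}_\infty\lesssim R$. By \eqref{eq:ball}, the integral of $|\widehat B|^2$ over $\{|\xi|\le R\}$ is therefore $O(nR^d)$ in the first case and $O(nR^2)$ in the second.

On $\{|\xi|\le1\}$ we use $\phi(2^s|\xi|)\le A(2^s|\xi|)^{-\varepsilon}$, and on $\{|\xi|>1\}$ we use $\phi(2^s|\xi|)\le A2^{-\varepsilon s}\phi(|\xi|)$. Sum over dyadic annuli up to radius $T_s^{1/d}$, and use the bound for $\norm B_2$ beyond that radius. This gives
\[
 \norm{B*\mu_s}_2^2\lesssim n2^{-2\varepsilon s}\Bigl(\sum_{j\le0}2^{2j(1-\varepsilon)}+\sum_{1\le2^{jd}\le T_s}e_j+T_s\,\phi(T_s^{1/d})^2\Bigr),
\]
where the last term is absent if $T_s=\infty$. By \eqref{eq:Lambda}, the bracket is $O(\Lambda(T_s))=O(2^{\varepsilon s})$. This proves \eqref{eq:L2}. Hence
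\[
 \Bigl\|\sup_k\Bigl|\sum_{s\ge1}B_{k,s}*\mu_k\Bigr|\Bigr\|_2\le\sum_{s\ge1}\Bigl(\sum_k\norm{B_{k,s}*\mu_k}_2^2\Bigr)^{1/2}\lesssim\norm f_1^{1/2}.
\]
Chebyshev's inequality now gives \eqref{eq:orlicz}.
\end{proof}

\subsection{The Hardy upper bound and conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
\step{Step 1. Atoms.}
Every $f\in H^1$ has an atomic decomposition of comparable norm in which all moments of degree less than $d$ vanish \cite[Chapter~III]{Stein}. Collecting atoms of similar size and position, we write
\[
 f=\sum_Qc_Qa_Q,\qquad c_Q\ge0,\qquad\sum_Qc_Q\lesssim\norm f_{H^1}.
\]
Here $Q$ runs over distinct dyadic cubes, $\supp a_Q\subseteq3Q$, $|a_Q|\le|Q|^{-1}$, and $a_Q$ has the stated vanishing moments.

\step{Step 2. Almost orthogonality.}
We claim that, for every family $\mathcal Q$ of these cubes,
\begin{equation}\label{eq:orth}
 \int\Bigl|\sum_{Q\in\mathcal Q}c_Q\widehat{a_Q}(\xi)\Bigr|^2\frac{\dd\xi}{|\xi|^d}\lesssim\sum_{Q\in\mathcal Q}c_Q^2.
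\end{equation}
By Fatou's lemma we may assume that $\mathcal Q$ is finite. Let $B_i$ be the sum of $c_Qa_Q$, and $\sigma_i^2$ the sum of $c_Q^2$, over the cubes in $\mathcal Q$ of side $2^i$. Bounded overlap gives $\norm{B_i}_2^2\lesssim2^{-id}\sigma_i^2$. If $2^iR\le1$ and $Q$ has side $2^i$ and center $x_Q$, Taylor's formula gives
\[
 |a_Q*\zeta_R(x)|\lesssim(2^iR)^dR^d(1+R|x-x_Q|)^{-d-1}.
\]
The right side has integral $O((2^iR)^d)$, and its sum over $Q$ is $O((2^iR)^d2^{-id})$. By the Cauchy--Schwarz inequality, $\norm{B_i*\zeta_R}_2^2\lesssim(2^iR)^{2d}2^{-id}\sigma_i^2$. Together with \eqref{eq:ball}, these two bounds yield
\[
 \Bigl(\int_{2^{j-1}<|\xi|\le2^j}|\widehat{B_i}|^2\frac{\dd\xi}{|\xi|^d}\Bigr)^{1/2}\lesssim2^{-|i+j|d/2}\sigma_i.
\]
Young's inequality for sequences proves \eqref{eq:orth}.

\step{Step 3. Three ranges of scales.}
It suffices to show that $|\{\M_\mu f>1\}|\lesssim\sum c_Q$. We divide the pairs $(Q,k)$ into three classes.

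First let $2^k\le\ell(Q)$. The supremum of $|a_Q*\mu_k|$ over these $k$ is supported in $C_\mu Q$ and has $L^2$ norm $O(|Q|^{-1/2})$. So its $L^1$ norm is $O(1)$.

Next let $\ell(Q)<2^k\le c_Q^{1/d}$. For these $k$, all the functions $a_Q*\mu_k$ are supported in one ball of measure $O(c_Q)$, which we discard.

Let $\mathcal Q_k$ be the family of cubes that remain at scale $k$. They satisfy $c_Q<2^{kd}$. Since $|\widehat\mu(2^k\xi)|^2\lesssim2^{-kd}|\xi|^{-d}$, \eqref{eq:orth} gives
\[
 \sum_k\Bigl\|\sum_{Q\in\mathcal Q_k}c_Qa_Q*\mu_k\Bigr\|_2^2\lesssim\sum_Qc_Q^2\sum_{k:\,2^{kd}>c_Q}2^{-kd}\lesssim\sum_Qc_Q.
\]
Chebyshev's inequality finishes the proof of (b).

The two equivalences at the end of the theorem follow from (a)--(d), because $\Phi(t)\asymp t$ when $\Lambda(\infty)<\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:par}}\label{sec:par}
A quadratic shear turns the translates of the parabola into lines. We therefore look for a density whose integrals along lines of slope $\theta$ have typical size $\theta$. It will be a critical branching system of needles. The multiplicity of projections grows here for the same reason as for the random Cantor sets of Peres and Solomyak \cite{PS}. Controlling it separately in each direction is in the spirit of Falconer's sets with prescribed projections \cite{Falconer}.

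\step{Step 1. A random density.}
Fix a large $T$ and put
\[
 \delta:=e^{-T},\qquad n:=\lceil T^2\delta^{-2}\rceil,\qquad
 \ell_i:=\Bigl(\frac\delta{10T}\Bigr)^i,\qquad m_i:=\frac{T\ell_i}n\qquad(1\le i\le n).
\]
Let $\tau$ be a random slope with density $\tau/(2T^2)$ on $[0,2T]$. Let $N_{i,\tau}$ be the uniform probability density on the needle
\[
 \{(s,\tau s+v):|s|\le\ell_i/2,\ |v|\le\delta\ell_i/2\}.
\]
Start with $u_0:=\ind{[0,1]^2}$. Given $u_{i-1}$, take a Poisson process $(y_j)$ of intensity $u_{i-1}/m_i$, take independent copies $\tau_j$ of $\tau$, and set
\[
 u_i:=m_i\sum_jN_{i,\tau_j}(\cdot-y_j).
\]
Then $\E\norm{u_i}_1=1$, and $u_i$ is supported in $[-1,2]\times\R$.

Fix $\theta\in[4,T]$ and define $p_i(c):=\int u_i(s,c+\theta s)\dd s$. Let $\rho_{i,\tau}$ be the same projection of $N_{i,\tau}$, and put $\alpha:=|\tau-\theta|+\delta$, so that $\delta\le\alpha\le3T$. Then $\rho_{i,\tau}$ is a probability density, supported in $[-\alpha\ell_i/2,\alpha\ell_i/2]$ and bounded by $2/(\alpha\ell_i)$.

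Restricting to $\tau\in[\theta,\theta+1]$ for the lower bound, and using $\tau\le\theta+\alpha$ for the upper bound, we find
\begin{equation}\label{eq:alpha}
 \frac\theta{2T}\le\E_\tau\frac1\alpha\le\frac{\theta\log(1+2T/\delta)+T}{T^2}\lesssim\frac\theta T.
\end{equation}
Given $u_{i-1}$, we have $p_i=m_i\sum_j\rho_{i,\tau_j}(\cdot-c_j)$, where $(c_j)$ is a Poisson process of intensity $p_{i-1}/m_i$. By Campbell's formula, the $r$th conditional cumulant of $p_i(c)$ is
\begin{equation}\label{eq:cumulant}
 m_i^{r-1}\bigl(p_{i-1}*\E_\tau\rho_{i,\tau}^r\bigr)(c).
\end{equation}

\step{Step 2. Upper bounds for the moments.}
Let $A_i:=\E\norm{p_i}_2^2$ and $B_i:=\E\norm{p_i}_3^3$. Then $A_0,B_0\le1$. By \eqref{eq:alpha},
\[
 m_i\int\E_\tau\rho_{i,\tau}^2\lesssim\frac\theta n,\qquad
 m_i^2\int\E_\tau\rho_{i,\tau}^3\le\frac{4T^2}{n^2\delta^2}\le\frac4n.
\]
Express the second and third moments through the cumulants \eqref{eq:cumulant}, and apply Young's inequality. This gives
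\[
 A_i\le A_{i-1}+\frac{C\theta}n,\qquad B_i\le B_{i-1}+\frac{C\theta}nA_{i-1}+\frac4n.
\]
Hence $A_i\lesssim\theta$ for $i\le n$, and $B_n\lesssim\theta^2$, with absolute constants.

\step{Step 3. A lower bound for the second moment.}
Write $\bar\rho_i:=\E_\tau\rho_{i,\tau}$. The formula for the variance of a Poisson sum gives
\[
 \E|\widehat{p_i}(\xi)|^2=|\widehat{\bar\rho_i}(\xi)|^2\,\E|\widehat{p_{i-1}}(\xi)|^2+m_i\,\E_\tau|\widehat{\rho_{i,\tau}}(\xi)|^2.
\]
Iterating this identity and integrating in $\xi$, we obtain
\[
 A_n\ge\sum_{i=1}^nm_i\,\E_\tau\int|\widehat{\rho_{i,\tau}}(\xi)|^2\prod_{j>i}|\widehat{\bar\rho_j}(\xi)|^2\dd\xi.
\]
Suppose that $|\xi|\le1/(8\alpha\ell_i)$. Then $|\widehat{\rho_{i,\tau}}(\xi)|\ge1/2$, and
\[
 \sum_{j>i}|\widehat{\bar\rho_j}(\xi)-1|\le\frac{3\pi T}{8\delta\ell_i}\sum_{j>i}\ell_j\le\frac14.
\]
So the integrand is bounded below on this interval, and \eqref{eq:alpha} gives
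\[
 A_n\gtrsim\sum_{i=1}^n\frac{m_i}{\ell_i}\,\E_\tau\frac1\alpha=T\,\E_\tau\frac1\alpha\ge\frac\theta2.
\]

\step{Step 4. The level set.}
Since $\E\norm{p_n}_1=1$, the region $\{p_n\le c_0\theta\}$ contributes at most $c_0\theta$ to $A_n$. For a small absolute constant $c_0>0$, H\"older's inequality therefore gives
\[
 \theta\lesssim\E\int_{\{p_n>c_0\theta\}}p_n^2\le B_n^{2/3}\bigl(\E\,|\{p_n>c_0\theta\}|\bigr)^{1/3}.
\]
Thus $\E\,|\{p_n>c_0\theta\}|\gtrsim1/\theta$ for every $\theta\in[4,T]$.

Let $f(y_1,y_2):=u_n(y_1,y_2+y_1^2)$, so that $\E\norm f_1=1$. For $2\le x_1\le T/2$ put $\theta:=2x_1$. The substitution $s=x_1-t$ gives
\[
 \M_{\rm par}f(x)\ge\frac1{x_1+1}\int u_n\bigl(s,\,x_2-x_1^2+2x_1s\bigr)\dd s\ge\frac{p_n(x_2-x_1^2)}\theta.
\]
Integrating in $x_2$ and then in $x_1$, we conclude that
\[
 \E\,|\{\M_{\rm par}f>c_0\}|\gtrsim\int_4^T\frac{\dd\theta}\theta=\log\frac T4.
\]
A weak type $(1,1)$ inequality would bound the left side independently of $T$. This proves Theorem~\ref{thm:par}.\qed

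\section{Proofs of the two Fourier lemmas}\label{sec:fourier}
\subsection{Flat digits}
\begin{proof}[Proof of Lemma~\ref{lem:RS}]
This is the usual unitary matrix argument for generalized Rudin--Shapiro sequences. Identify $G$ with the additive group of the field $\mathbb F_q$. Write $c=\sum_{i=0}^{n-1}h^ic_i$ with $c_i\in\{0,\dots,h-1\}^d$, and define, using multiplication in $\mathbb F_q$,
\[
 g_n(c):=c_0+\sum_{i=1}^{n-2}c_ic_{i+1}.
\]
On a block only $c_0$ varies, so $g_n$ is bijective there.

The sum over $c_0$ splits off as a factor of modulus at most $q$. This settles the case $n=1$. For $n\ge2$, the other factor equals
\[
 \mathbf1^{\mathsf T}D_1UD_2U\cdots UD_{n-1}\mathbf1,\qquad U:=\bigl(\chi(st)\bigr)_{s,t\in\mathbb F_q},
\]
where $\mathbf 1\in\mathbb C^q$ is the vector of ones and $D_i$ is diagonal with entries $e^{-2\pi\sqrt{-1}\,h^ic_i\cdot\xi}$. Since $\chi$ is nontrivial, $UU^*=qI$. There are $n-2$ factors $U$, and $|\mathbf1|^2=q$. So this expression has modulus at most $q^{n/2}$.
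\end{proof}

\subsection{Sharing the oscillation among scales}
\begin{proof}[Proof of Lemma~\ref{lem:flat}]
\step{Step 1. One cube for each frequency scale.}
By \eqref{eq:Lambda}, $\sum e_j=\infty$. Let $N$ be the least integer with $\gamma\sum_{j=0}^Ne_j\ge2^{d+1}$. Since $e_0=1$ and $e_{j+1}\le2^de_j$, we have $N\ge1$ and
\[
 \Lambda(2^{Nd})\lesssim\sum_{j=0}^Ne_j\lesssim\gamma^{-1}.
\]
For $0\le j\le N$, let $v_j$ be the largest volume of a dyadic subcube of $[0,1)^d$ that does not exceed $\gamma e_j$. Then $v_j\ge\min\{1,2^{-d}\gamma e_j\}$. So either some $v_j$ equals $1$, or $\sum v_j\ge2$.

Call $j$ admissible if $v_j\ge q2^{-jd}$. The other indices have total volume at most
\[
 \sum_{j\ge0}\min\{\gamma2^{jd},q2^{-jd}\}\le4(\gamma q)^{1/2}<1.
\]
In both cases, therefore, the admissible volumes add up to at least $1$. Place dyadic cubes of these volumes in $[0,1)^d$, in decreasing order of size, until no room is left. At each step the uncovered part is a union of dyadic cubes of the current size. We obtain a partition of $[0,1)^d$ into cubes $I_j$ with $|I_j|=v_j$, indexed by distinct admissible $j$.

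\step{Step 2. The cells.}
Since $\ell(I_j)\ge h2^{-j}$, there is $n_j\ge1$ with
\[
 2^{-j}\le r_j:=\ell(I_j)h^{-n_j}<h2^{-j}.
\]
Divide $I_j$ into $q^{n_j}$ cells of side $r_j$, indexed in the natural way by $c\in\{0,\dots,h^{n_j}-1\}^d$. On the cell with index $c$, set $g:=g_{n_j}(c)$. Fix $b\in C_c^\infty((0,1)^d)$ with $0\le b\le1$ and $b=1$ on $[\eta,1-\eta]^d$. On each cell, let $\beta$ be the rescaled copy of $b$. Property (ii) is clear, and (i) holds because $g_{n_j}$ is bijective on blocks.

\step{Step 3. The Fourier estimate.}
By Lemma~\ref{lem:RS}, the Fourier transform of $V_\chi\ind{I_j}$ has modulus at most
\begin{align*}
 r_j^dq^{1+n_j/2}|\widehat b(r_j\xi)|&=q\,(v_jr_j^d)^{1/2}|\widehat b(r_j\xi)|\\
 &\le C_\eta q^{3/2}\gamma^{1/2}\phi(2^j)(1+2^{-j}|\xi|)^{-L-1}.
\end{align*}
We sum this over $j\ge0$. The upper bound in \eqref{eq:gauge} gives $\sum_{2^j\ge|\xi|}\phi(2^j)\lesssim\phi(|\xi|)$. For $2^j<|\xi|$, the lower bound gives $\phi(2^j)\le A(2^{-j}|\xi|)^L\phi(|\xi|)$, so these terms also add up to $O(\phi(|\xi|))$. This proves (iii).
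\end{proof}

\end{document}
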